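\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Asymptotic Existence of Generalized Hadamard Matrices
and Symmetric Nets over All Finite Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An asymptotic existence theorem is proved for generalized Hadamard
matrices over an arbitrary finite abelian group $G$. For every
$\varepsilon>0$ there is an integer $c$ such that a generalized
Hadamard matrix over $G$ of order $c^tn$ exists for all $n\ge3$ and
all $t\ge(\log\log n)^{1+\varepsilon}$. In particular, the conjecture
that only groups of prime power order admit such matrices fails for
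every abelian group whose order is not a prime power, and for every
$g\ge2$ the indices $\mu$ of class-regular symmetric $(\mu,g)$-nets
have gaps $\mu^{o(1)}$. The main step is a construction of orthogonal
designs over $G$, in any number of variables, without zero entries.
\end{abstract}

\section{Introduction}

Let $G$ be a group of order $g\ge2$. A square matrix $(h_{ij})$ of
order $g\mu$ with entries in $G$ is a {\em generalized Hadamard
matrix} $H(\mu,g)$ if, for any two distinct rows $i$ and $j$, each
element of $G$ occurs $\mu$ times among the quotients
$h_{is}h_{js}^{-1}$. These matrices correspond to the class-regular
symmetric $(\mu,g)$-nets with group $G$ \cite{BJL}. The case $g=2$ is
that of ordinary Hadamard matrices.

Small orders have been studied by computer. For example, Harada, Lam,
Munemasa and Tonchev \cite{HLMT} classified the matrices $H(6,3)$ and
their nets. The general problem is to decide which groups and which
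orders occur. The published examples known to us are all over
$p$-groups (see \cite{EFO}, and \cite{BCLS} for the group $\ZZ_6$),
and it has been conjectured that no other group occurs \cite{Hi}.

As for the orders, Seberry \cite{Se} proved that a Hadamard matrix of
order $2^tn$ exists once $t$ exceeds about $2\log_2n$. Craigen
\cite{Cr} reduced the constant, and $t=o(\log n)$ is now known to
suffice (see \cite{Ma} and \cite[Section 3]{Yo}). Over an elementary
abelian group of odd order $q$, de Launey and Dawson \cite{LD},
extending work of Butson \cite{Bu}, constructed an $H(\mu,q)$ whenever
$\mu$ is the order of a Hadamard matrix and $q$ is large in terms
of $\mu$.

Here we prove a theorem of Seberry's type for every finite abelian
group, with an exponent that grows much more slowly than $\log n$.

\begin{thm}\label{main}
Let $G$ be a nontrivial finite abelian group and let $\varepsilon>0$.
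There is a positive integer $c$ such that a generalized Hadamard matrix
over $G$ of order $c^tn$ exists for all integers $n\ge3$ and
$t\ge(\log\log n)^{1+\varepsilon}$.
\end{thm}

Taking $\varepsilon=1/2$, $t=\lceil(\log\log x)^{3/2}\rceil$ and
$n=\lceil x/c^t\rceil$ gives the following.

\begin{cor}
Let $G$ be an abelian group of any order $g\ge2$. For all large $x$
there is a class-regular symmetric $(\mu,g)$-net with group $G$ and
\[
x\le g\mu\le x+\exp\big((\log\log x)^2\big).
\]
\end{cor}

The constant $c$ is very large, and it may have prime factors that do
not divide $2g$. We do not show that $t$ can be bounded, and the proof
does not cover non-abelian groups.

The classical proofs for $g=2$ substitute complementary sequences into
orthogonal designs, and the designs depend on the element $-1$. In
Section \ref{Sec:OD} we find a substitute for $-1$ over $G$. It yields
orthogonal designs with many zero entries. The zeros are removed in
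Section \ref{Sec:GH}, using the decompositions of Section
\ref{Sec:T}. The sequences are constructed in Section \ref{Sec:A}.

\section{Weighing matrices and orthogonal designs over abelian groups}
\label{Sec:OD}

From now on $G$ is abelian. Let
\[
R=\QQ[G]\Big/\Big(\sum_{\gamma\in G}\gamma\Big),
\]
with the involution $\gamma^*=\gamma^{-1}$. For a matrix, $*$ denotes
the conjugate transpose. A square matrix $M$ over a commutative ring
with involution is {\em orthogonal of norm $\nu$} if
$MM^*=M^*M=\nu I$. Over $R$ the norm is understood to be a positive
rational number, and then either equation implies the other.

A matrix is {\em full} if its entries lie in $G$, and {\em flat} if
they lie in $G\cup\{0\}$. For a multiplicative group $S$ of positive
rationals, it is {\em $S$-flat} if they lie in $SG\cup\{0\}$. Thus a
generalized Hadamard matrix is the same as a full orthogonal matrix
over $R$. A flat orthogonal matrix is a {\em weighing matrix}, and its
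norm is its {\em weight}. Kronecker products show that the weights are
closed under multiplication. Let $\Lambda$ be the group of quotients
of two weights.

We write $J$ for the all-one matrix and $\Pi_v=I-J/v$ for the
projection onto the vectors of length $v$ with sum zero. A {\em line}
of a matrix is a row or a column. The first lemma is a form of the
spread construction \cite{Di}.

\begin{lem}\label{spread}
Let $r\equiv-1\pmod{g^2}$ be an odd prime and let $q=r^2$. There are
flat translation-invariant matrices $Q_1,Q_2,Q_3$, indexed by $\FF_q$,
with zero line sums and
\[
Q_iQ_i^*=q\Pi_q,\qquad Q_1Q_2=rQ_3.
\]
There is also a weighing matrix $C$ of order $q+1$ and weight $q$ with
zero diagonal. In particular, $q\in\Lambda$.
\end{lem}
\begin{proof}
For $0\le j\le r$, let $L_j(x,y)$ be $1$ if $x-y$ lies in the $j$th
one-dimensional $\FF_r$-subspace of $\FF_q$, and $0$ otherwise. Then
$L_j=rP_j+J/r$, where the $P_j$ are mutually orthogonal projections
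with sum $\Pi_q$. Choose $f_1,f_2$ so that $(f_1(j),f_2(j))$ takes
all values in $G\times G$ equally often, and let $f_3=f_1f_2$. Put
\[
Q_i=\sum_jf_i(j)L_j=r\sum_jf_i(j)P_j.
\]
The first expression shows that $Q_i$ has zero diagonal and all other
entries in $G$. The second gives the identities. Bordering $Q_1$ by
ones, with a zero in the corner, gives $C$.
\end{proof}

We call $C$ a {\em conference matrix}. We fix $r$ and $q$ for the rest
of this section.

Let $\lambda\in\QQ$ be nonzero. An {\em $S$-flat $\lambda$-switch} is
a triple $(U,W,V)$ of orthogonal matrices over $R$ of the same order,
with $U$ and $V$ of norm $1$, such that
\[
W,\quad UW,\quad WV,\quad \lambda UWV
\]
are $S$-flat. Its norm is the norm of $W$.

\begin{lem}\label{switch}
Let $M=(\lambda_{ij}m_{ij})$ be orthogonal of norm $\nu$ over a
commutative ring with involution containing $R$, where the
$\lambda_{ij}$ are nonzero rationals.
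\begin{enumerate}
\item[\rm(a)] If all $\lambda_{ij}=\pm1$ and there is an $S$-flat
$(-1)$-switch of norm $1$, then there is an orthogonal matrix of norm
$\nu$ whose nonzero entries lie in the sets $SGm_{ij}$.
\item[\rm(b)] If all $\lambda_{ij}\in\Lambda$, then there is an
orthogonal matrix with norm in $\Lambda\nu$ whose nonzero entries lie
in the sets $Gm_{ij}$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $(U_{ab},W_{ab},V_{ab})$ is a $\lambda_{ab}$-switch for
each position $(a,b)$. Replace the $(i,j)$ entry of $M$ by the block
\[
\lambda_{ij}m_{ij}\bigotimes_{(a,b)}
U_{ab}^{\delta_{ia}}W_{ab}V_{ab}^{\delta_{jb}}.
\]
The result is $M\otimes\bigotimes W_{ab}$ multiplied on both sides by
block diagonal matrices of norm $1$, so it is orthogonal. The factor
with $(a,b)=(i,j)$ is the only one containing both $U$ and $V$, and it
absorbs $\lambda_{ij}$. This proves (a), since $(1,1,1)$ is a
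$1$-switch.

For (b), multiply $M$ by a weight so that every $\lambda_{ij}$ becomes
a weight. If $E$ is a weighing matrix of weight $\lambda$, define
$U,W,V$ by
\[
W=E\otimes I\otimes I,\quad UW=I\otimes E\otimes I,\quad
WV=I\otimes I\otimes E.
\]
Then $\lambda UWV=E^*\otimes E\otimes E$, so this is a flat
$\lambda$-switch of norm $\lambda$.
\end{proof}

Let $x_i,x_i^*$ be commuting indeterminates. The familiar recursion
\begin{equation}\label{rec}
A_1=(x_1),\qquad
A_{k+1}=\begin{pmatrix}A_k&x_{k+1}I\\-x_{k+1}^*I&A_k^*\end{pmatrix}
\end{equation}
gives an orthogonal matrix $A_k$ of norm $\sum_{i\le k}x_ix_i^*$.
Setting all $x_i=1$ gives a $(0,\pm1)$-matrix of norm $k$.

For the additive group of a field of odd order, quadratic forms supply
a $(-1)$-switch. This is the mechanism behind \cite{Bu,LD}; see
\cite{Sz}. We write this group as $\{T_a\mid a\in\FF_v\}$ and denote
the corresponding ring $R$ by $R_v$.

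\begin{lem}\label{gauss}
Let $v$ be an odd prime power. Over $R_v$ there are
$\langle v\rangle$-flat orthogonal matrices $\kappa,\kappa'$ of norm
$1$ with $\kappa^2=-\kappa'$, and a $\langle v\rangle$-flat orthogonal
matrix $B_k$ of norm $k$ for every integer $k\ge1$.
\end{lem}
\begin{proof}
Let $N:\FF_{v^2}\to\FF_v$ be the norm map, and for $x,y\in\FF_{v^2}$
put
\[
\kappa(x,y)=v^{-1}T_{N(x-y)},\qquad
\kappa'(x,y)=v^{-1}T_{N(x-y)/2}.
\]
For $x\ne z$ the function $N(x-y)-N(z-y)$ of $y$ is affine and
nonconstant, so $\kappa\kappa^*=I$. Since $N$ takes each nonzero value
$v+1$ times, $\sum_yT_{2N(y)}=-v$. The identity
\[
N(x-y)+N(y-z)=2N\big(y-(x+z)/2\big)+N(x-z)/2
\]
now gives $\kappa^2=-\kappa'$. Hence $(\kappa,I,\kappa)$ is a
$(-1)$-switch, and $B_k$ is obtained from (\ref{rec}) and Lemma
\ref{switch}(a).
\end{proof}

Our aim is to carry this switch over to $G$. Let $\cT_v$ be the
commutative ring of translation-invariant matrices over $R$, indexed
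by $\FF_v$, with zero line sums. Its identity is $\Pi_v$. It is an
$R_v$-algebra, with $T_a$ acting as the permutation matrix of a
translation. A matrix over $\cT_v$ is also a block matrix over $R$,
and flatness refers to its entries in $R$.

Let $V=\FF_q^d$. Choose one nonzero linear form on $V$ from each
proportionality class, and call the chosen forms {\em directions}.
Then $R^V$ is the orthogonal sum of the constants and the spaces
\[
Z_\ell=\Big\{f\circ\ell\ \Big|\ f\in R^{\FF_q},\ \sum_af(a)=0\Big\},
\]
one for each direction. For a $q\times q$ matrix $A$ put
\[
A[\ell,\ell'](x,y)=q^{1-d}A(\ell x,\ell'y)\qquad(x,y\in V),
\]
as in McFarland's construction \cite{Mc}. If $A\in\cT_q$, this matrix
maps $f\circ\ell'$ to $(Af)\circ\ell$ and annihilates all summands
other than $Z_{\ell'}$. The maps $f\mapsto f\circ\ell$ all multiply
inner products by the same constant. For a matrix over $\cT_q$ we
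apply this notation to each block.

\begin{lem}\label{lift}
If $M$ is an orthogonal matrix over $R$ with entries in
$\{0\}\cup G\cup(q^2-1)G$, then its norm $\nu$ lies in $\Lambda$.
\end{lem}
\begin{proof}
The norm is an integer, and we may assume $\nu\ge2$. Apply Lemma
\ref{gauss} with $v=q$, and put
\[
u_1=q^{-1}Q_1(B_r^*\otimes B_r\otimes I),\qquad
u_2=q^{-1}Q_2(B_r\otimes I\otimes B_r).
\]
These matrices are orthogonal of norm $1$ over $\cT_q$, and
$u_2u_1=q^{-1}Q_3(I\otimes B_r\otimes B_r)$. Taking direct sums of
copies, we may assume that $B_\nu$ and $B_{\nu-1}$ have the same
order. The matrices
\[
X_0=u_1\otimes B_\nu,\quad X_1=u_1\otimes B_{\nu-1},\quad
X_2=u_2\otimes B_{\nu-1}^*,\quad X_3=u_2u_1\otimes I
\]
over $\cT_q$ are $\Lambda$-flat and have a common order $s$. Since
$X_1X_3^*=X_2^*$, both $X_0$ and
\begin{equation}\label{dil}
\begin{pmatrix}-I&X_1\\X_2&X_3\end{pmatrix}
\end{equation}
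are orthogonal of norm $\nu$ over $\cT_q$.

Call a position of $M$ {\em heavy} if its entry lies in $(q^2-1)G$.
Take $d$ large. To each heavy position assign a linear surjection
$\pi:V\to\FF_q^2$, and to each of the $q+1$ directions $\ell$ that
factor through $\pi$ assign a further direction $\ell'$. We do this so
that no direction is used twice.

Let $m$ be the order of $M$, let $E_{ab}$ be the matrix units, and let
$P$ be a cyclic permutation matrix of large order $p$. We build a
matrix on $R^m\otimes R^V\otimes R^s\otimes R^p$ as a sum of three
kinds of terms. Write
$Z_{a,\ell}=e_a\otimes Z_\ell\otimes R^s\otimes R^p$.

First, for each nonzero entry $\gamma$ or $(q^2-1)\gamma$ of $M$, in
position $(a,b)$, take $\gamma E_{ab}\otimes D\otimes I\otimes I$.
Here $D=q^{-d}J$ if the position is not heavy. If it is heavy,
$D(x,y)$ is $q^{2-d}$ for $\pi x\ne\pi y$ and $0$ otherwise. In the
heavy case $D$ acts as $q^2-1$ on the constants, as $-1$ on $Z_\ell$
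if $\ell$ factors through $\pi$, and as $0$ on every other $Z_\ell$.
So these terms together act as $M$ on the vectors that are constant
along $V$.

Second, for each heavy position and each of its directions $\ell$,
take
\[
\gamma E_{ab}\otimes\big(X_1[\ell,\ell']\otimes P^i
+X_2[\ell',\ell]\otimes P^j+X_3[\ell',\ell']\otimes P^{i+j}\big).
\]
By (\ref{dil}), this term and the first term at $(a,b)$ together map
$Z_{b,\ell}\oplus Z_{b,\ell'}$ orthogonally, with norm $\nu$, onto
$Z_{a,\ell}\oplus Z_{a,\ell'}$.

Third, match the remaining summands $Z_{b,\ell_2}$ of the domain
bijectively with the remaining summands $Z_{a,\ell_1}$ of the range,
and for each pair take $E_{ab}\otimes X_0[\ell_1,\ell_2]\otimes P^h$.

Choose all the exponents $i,j,i+j,h$ to be distinct and nonzero
modulo $p$. Then the terms have disjoint supports, so their sum is
$\Lambda$-flat. It is orthogonal of norm $\nu$. By Lemma
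\ref{switch}(b) some weight lies in $\Lambda\nu$.
\end{proof}

\begin{lem}\label{sign}
Let $\Lambda'$ be the group generated by $\Lambda$ and $q^2-1$. There
is a $\Lambda'$-flat $(-1)$-switch of norm $1$ over $R$.
\end{lem}
\begin{proof}
Let $v=q^2$, and identify $\FF_v$ with $V=\FF_q^2$. Let
$\ell_1,\dots,\ell_{q+1}$ be the directions, let
$\gamma_1,\dots,\gamma_{g-1}$ be the nonidentity elements of $G$, and
let $P$ be a cyclic permutation matrix of order $q+2$. The matrix
$A=q^{-1}Q_1\otimes C$ has norm $1$ over $\cT_q$. Put
\begin{align*}
u&=\sum_{j=1}^{q+1}A[\ell_j,\ell_j]\otimes P^j,\\
M&=q\sum_{j<g}\gamma_jI_q[\ell_j,\ell_j]\otimes I\otimes I
+q\sum_{j\ge g}A[\ell_j,\ell_j]\otimes P^j.
\end{align*}
Then $u$ is $\Lambda$-flat and orthogonal of norm $1$ over $\cT_v$.
The matrix $I_q[\ell,\ell]$ is the projection onto the sum of $Z_\ell$
and the constants, and $\sum_j\gamma_j=-1$. Hence $M$ is orthogonal of
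norm $v$ over $R$, its diagonal entries are $-1$, and its other
entries lie in $\Lambda G\cup\{0\}$. Let $m$ be its order. The matrix
$L=(M+I)/(v-1)$ is $\Lambda'$-flat, has zero diagonal, and satisfies
\[
(v-1)L^*L=I+L+L^*.
\]

Let $Y$ be the matrix whose columns are the vectors
\[
e_x\otimes e_b+e_0\otimes Le_b\in R^{\FF_v}\otimes R^m
\qquad(x\ne0,\ 1\le b\le m),
\]
and let $\Theta=(\Pi_v\otimes I)Y$. The entry of $\Theta^*\Theta$ in
position $((x,b),(x',b'))$ is
\[
\delta_{xx'}\delta_{bb'}
+v^{-1}\big((v-1)L^*L-I-L-L^*\big)_{bb'}=\delta_{xx'}\delta_{bb'}.
\]
By counting dimensions over $\QQ$, we see that $\Theta$ is an isometry
onto the image of $\Pi_v\otimes I$.

Let a matrix $X$ of order $s$ over $\cT_v$ act on the first and last
factors of $R^{\FF_v}\otimes R^m\otimes R^m\otimes R^s$, and let
$\sigma$ interchange the two middle factors. Put
\[
\Phi(X)=(\Theta\otimes I\otimes I)^*\sigma X(\Theta\otimes I\otimes I)
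=(Y\otimes I\otimes I)^*\sigma X(Y\otimes I\otimes I).
\]
If $X,X',X''$ are orthogonal of norm $1$ and of the same order, then
so are their images, and
$\Phi(X)\Phi(X')^{-1}\Phi(X'')=\Phi(XX'^{-1}X'')$. Since $L$ has zero
diagonal, a column of $Y$ has at most one nonzero entry in each
$R^{\FF_v}\otimes e_a$. Because of $\sigma$, each entry of $\Phi(X)$
is therefore zero or a single product of entries of $Y^*$, $X$ and
$Y$. Thus $\Phi$ preserves $\Lambda'$-flatness.

Finally, define $U,W,V$ by $W=\Phi(u\otimes I)$ and
$UW=WV=\Phi(u\otimes\kappa)$. Then
$-UWV=-\Phi(u\otimes\kappa^2)=\Phi(u\otimes\kappa')$.
\end{proof}

An {\em orthogonal design over $G$} in $k$ variables is a matrix with
entries of the forms $0$, $\gamma x_i$ and $\gamma x_i^*$
($\gamma\in G$) which is orthogonal of norm $w\sum_{i\le k}x_ix_i^*$
over $R[x_i,x_i^*]$, for some positive rational $w$. Each of its lines
then has exactly $wk$ nonzero entries. We may substitute for the
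variables any matrices which, together with their conjugate
transposes, commute in pairs.

\begin{thm}\label{sparse}
For every $k$ there is an orthogonal design over $G$ in $k$ variables.
\end{thm}
\begin{proof}
Lemma \ref{lift}, applied to the $1\times1$ matrix $(q^2-1)$, shows
that $(q^2-1)^2\in\Lambda$. Hence
$\Lambda'=\Lambda\cup(q^2-1)\Lambda$. Take a $(0,\pm1)$-matrix of norm
$q^2-1$. Lemmas \ref{sign} and \ref{switch}(a) turn it into a
$\Lambda'$-flat orthogonal matrix of the same norm. Lemma
\ref{switch}(b) then gives an orthogonal matrix with entries in
$\{0\}\cup G\cup(q^2-1)G$ and norm in $(q^2-1)\Lambda$. A second
application of Lemma \ref{lift} shows that $\Lambda'=\Lambda$. Now
apply parts (a) and (b) of Lemma \ref{switch}, in this order, to the
matrix $A_k$ of (\ref{rec}).
\end{proof}

\section{Resolvable decompositions of the all-one matrix}
\label{Sec:T}

The {\em support} of a matrix, or of a block matrix, is the
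$(0,1)$-matrix that marks its nonzero entries, or blocks. A {\em
replica} of a square matrix $N$ is any matrix obtained from a direct
sum of copies of $N$ by permuting rows and columns. For a block matrix
we permute block rows and block columns.

The next lemma belongs to the decomposition theory of Wilson \cite{Wi}
and H\"aggkvist \cite{Ha}. We give a proof because we must control the
prime factors of the number of parts.

\begin{lem}\label{tile}
Let $N$ be a $(0,1)$-matrix of order $m$ with all line sums $d\ge1$,
and let $e\ge3$ be an integer with $m\mid ed$. There is an exponent
$j$ such that, for every positive multiple $h$ of $e^j$, the all-one
matrix of order $hd$ is a sum of $h$ replicas of $N$.
\end{lem}
\begin{proof}
Passing to a replica, we may assume that $m=e^2d$ and that $N$ is a
direct sum of at least three copies of the original matrix. Choose
$(a,b)$ in the first copy with $N_{ab}=1$, a row $a'$ in the second,
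and a column $b'$ in the third. If $\tau,\tau'$ are the matrices of
the transpositions $(a\,a')$ and $(b\,b')$, then
\[
(I-\tau)N(I-\tau')=(e_a-e_{a'})(e_b-e_{b'})^T.
\]
So every integer matrix with zero line sums is an integer combination
of replicas of order $m$. This applies to $J-e^2N$, and hence $J$ is
such a combination. The sum of all replicas of order $m$ is a positive
multiple of $J$. It follows that, for every large integer $\lambda$,
there is a list of replicas with sum $\lambda J$. Fix such a list with
$\lambda$ a power of $e$. At each position $(a,b)$, label the
$\lambda$ members $N'$ of the list that cover it by distinct elements
$i(N',a,b)\in\ZZ_\lambda$.

Let $X=\ZZ_\lambda^m\times\ZZ_\lambda$, and define
$\phi((x,\xi),(y,\eta))=x\cdot y+\xi+\eta$ on $X\times X$. For
$s,t\in\ZZ_\lambda^m$ and $\zeta\in\ZZ_\lambda$, the pair of maps
\begin{align*}
(x,\xi)&\mapsto(x+s,\ \xi-x\cdot t+\zeta),\\
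(y,\eta)&\mapsto(y+t,\ \eta-s\cdot y-s\cdot t-\zeta)
\end{align*}
preserves $\phi$. Given two elements of $X\times X$ with the same
value of $\phi$, exactly one triple $(s,t,\zeta)$ takes the first to
the second.

Consider the square array with rows and columns indexed by
$\{1,\dots,m\}\times X$. Place each $N'$ in it by sending row $a$ to
$(a,(e_a,0))$ and column $b$ to $(b,(y_b,0))$, where the $a$th
coordinate of $y_b$ is $i(N',a,b)$ whenever $N'_{ab}=1$. The images of
these placed copies under all triples $(s,t,\zeta)$ cover every cell
exactly once. Each line of the array meets $\rho=e^2\lambda^{m+1}$ of
the images.

Label the images $\beta$ that meet a line $l$ by distinct elements
$o(\beta,l)\in\ZZ_\rho$, and replace $l$ by the $\rho$ lines $(l,z)$,
$z\in\ZZ_\rho$. For $(z,z')\in\ZZ_\rho^2$, move each $\beta$ to the
rows $(l,o(\beta,l)+z)$ and the columns $(l',o(\beta,l')+z')$. For
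fixed $(z,z')$ the moved copies partition the rows and the columns, so
they form a replica of $N$. These $\rho^2$ replicas have sum $J$, and
$\rho^2$ is a power of $e$. For a multiple of $\rho^2$, take Kronecker
products with a set of permutation matrices whose sum is $J$.
\end{proof}

\begin{lem}\label{arith}
Let $N$ be a square $(0,1)$-matrix with constant positive line sums.
There are a weighing matrix with support $N'$ and a conference matrix
of some order $k$ such that, for every positive multiple $h$ of $k$,
some all-one matrix is a sum of $h$ replicas of $N\otimes N'$.
\end{lem}
\begin{proof}
Let $s=(12g^2)^2$. Fix an orthogonal design over $G$ in $s$ variables,
of order $m_0$, and let $m$ be the order of $N$. We claim that there
are odd primes $r_1,\dots,r_s\equiv-1\pmod{g^2}$ with
\[
r_1^2+\dots+r_s^2\equiv0\pmod{2^smm_0}.
\]
By Dirichlet's theorem it suffices to solve $\sum r_i^2=0$ in $p$-adic
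units, with $r_i\equiv-1\pmod{g^2}$, for each prime $p$. If
$p\mid6g$, take $r_2=\dots=r_s=-1$ and $r_1=-\sqrt{1-s}$, given by the
binomial series. Otherwise $p\ge5$. Then zero is a sum of four nonzero
squares modulo $p$ by the Cauchy--Davenport theorem, Hensel's lemma
lifts this relation, and $4\mid s$.

Substitute conference matrices of weights $r_i^2$, acting on different
tensor factors, into the design. This gives a weighing matrix whose
weight is divisible by $2^smm_0$ and whose order is $2^sm_0e$, where
$e=\prod_i(r_i^2+1)/2$. If $N'$ is its support, Lemma \ref{tile}
applies to $N\otimes N'$ with this $e$, and gives an exponent $j$. The
prime factors of $e$ are congruent to $1$ modulo $4$ and do not divide
$g$. So there is an odd prime $r\equiv-1\pmod{g^2}$ with
$e^j\mid r^2+1$. Take $k=r^2+1$.
\end{proof}

\section{Generalized Hadamard matrices and orthogonal designs without
zeros}\label{Sec:GH}

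Let $U$ be a finite abelian group, and let $P$ be a rational
orthogonal projection, indexed by $U$ and invariant under
translations. A {\em list for $P$} is a nonempty finite list of full
translation-invariant matrices $A$ such that $A=PA$ and $\sum AA^*$ is
a positive rational multiple of $P$.

\begin{lem}\label{split}
For every $h\ge1$ there are a finite abelian group $U$ and mutually
orthogonal projections $P_1,\dots,P_h$ of equal rank and with sum $I$,
each of which has a list.
\end{lem}
\begin{proof}
Let $U=\ZZ_u$, where $g\mid u$. The matrix $J$ alone is a list for
$J/u$. The circulants whose first row contains all elements of $G$
equally often form a list for $\Pi_u$. Indeed, by symmetry the
off-diagonal entries of $\sum AA^*$ are equal, and its line sums are
zero. Kronecker products of lists are lists. A sum of mutually
orthogonal projections with lists also has a list: repeat the lists
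until their multipliers agree, and join them.

Now put $u=2gh$, $a=u-1$, $b=2u-1$, $B=2hb$ and $t=2hB$, and let
$U=\ZZ_u^t\times\ZZ_{2u}^t$. Choosing one of the two projections on
each factor, we write $I$ as a sum of projections with lists, of which
$\binom ti\binom tj$ have rank $a^ib^j$. It remains to divide these
into $h$ classes of equal total rank.

Set aside $hB$ projections of rank $a$ and $hB$ of rank $b$. Take the
others in order of decreasing rank, and put each in a class whose
current total is least. The final average $\bar m$ of the totals is an
integer, since $h$ divides $|U|$. Let $x$ be the rank of the last
member of a class with the largest total, and let $y$ be the total
rank distributed after it. That class has total at most
$\bar m+x-y/h$. If $x=a^ib^j$ with $i+j\ge2$, then at least $t/2$
projections of rank $x/a$ or $x/b$ come later, so $y\ge hx$. Otherwise
$x\le b$. Hence every total is at most $\bar m+b$, and so has the form
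$\bar m+\delta$ with $|\delta|\le hb$.

Give such a class $B+2\delta$ of the reserved projections of rank $a$
and $B-\delta$ of those of rank $b$. This uses the reserve exactly,
because the numbers $\delta$ have sum zero. Since $b=2a+1$, every
total becomes $\bar m+B(a+b)$.
\end{proof}

The next two proofs combine matrices with complementary supports by
means of rank one blocks, a device that goes back to Kharaghani
\cite{Kh}.

\begin{thm}\label{exist}
For every positive integer $L$ there is a generalized Hadamard matrix
over $G$ whose order is divisible by $L$.
\end{thm}
\begin{proof}
The order of the following choices matters. In particular, $h$ and $m$
are fixed before the conference matrix is chosen.

Fix an orthogonal design $D$ over $G$ in $g$ variables. By Lemma
\ref{tile}, some all-one matrix is a sum $N_1+\dots+N_h$ of replicas
of the support of $D$. Let $m$ be its order.

Apply Lemma \ref{split} with this $h$. By repetition we may assume
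that all $h$ lists have the same length $K$, a multiple of $L$.
Comparing traces shows that their multipliers are then equal. Fix an
orthogonal design over $G$ in $K^2$ variables, with support $N$. For
each pair $(i,j)$, substitute into it the matrices $A\otimes A'$, with
$A$ in the list for $P_i$ and $A'$ in the list for $P_j$. Then
multiply every block on the right by the permutation matrix that
interchanges the factors of $U\times U$.

Apply Lemma \ref{arith} to $N$, and take the Kronecker product of each
of these $h^2$ block matrices with the weighing matrix given there.
We obtain block matrices $M_{ij}$, all with support $N\otimes N'$.
Their nonzero blocks $X$ are full matrices indexed by $U\times U$, and
\begin{equation}\label{Mij}
X=X(P_j\otimes P_i),\qquad
M_{ij}M_{ij}^*=\nu I\otimes P_i\otimes P_j,
\end{equation}
where $\nu$ does not depend on $(i,j)$.

Let $C$ be the conference matrix of order $k$ from Lemma \ref{arith}.
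The matrices $C+\gamma I$ ($\gamma\in G$) are full, they commute with
one another and with their conjugate transposes, and
\[
\sum_{\gamma\in G}(C+\gamma I)(C+\gamma I)^*=gkI.
\]
Substituting them into $D$ and taking replicas, we obtain weighing
matrices $F_1,\dots,F_h$ of order $mk$ and of a common weight $w$,
where $F_i$ has support $N_i\otimes J$. Let $f_{i\alpha}$ be column
$\alpha$ of $F_i$. For each $\alpha$, the supports of
$f_{1\alpha},\dots,f_{h\alpha}$ partition the $mk$ coordinates.

By Lemma \ref{arith}, some all-one matrix is a sum of $mk$ replicas
$N^\alpha$ of $N\otimes N'$, where $1\le\alpha\le mk$. Let
$M_{ij}^\alpha$ be a replica of $M_{ij}$ with support $N^\alpha$. It
again satisfies (\ref{Mij}). Put
\[
H=\sum_{\alpha,i,j}M_{ij}^\alpha\otimes f_{i\alpha}f_{j\alpha}^*.
\]
A block position in the first factor belongs to exactly one
$N^\alpha$. For this $\alpha$, a position in the second factor lies in
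the support of exactly one $f_{i\alpha}f_{j\alpha}^*$. Hence $H$ is
full.

In $HH^*$, the products of terms with different pairs $(i,j)$ vanish
by the first equation of (\ref{Mij}). Those with the same $(i,j)$ and
different $\alpha$ vanish because the columns of $F_j$ are orthogonal.
Therefore
\[
HH^*=\nu w\sum_{i,j}I\otimes P_i\otimes P_j\otimes
\sum_\alpha f_{i\alpha}f_{i\alpha}^*=\nu w^2I.
\]
The order of $H$ is divisible by the line sum of $N$, and so by $L$.
\end{proof}

\begin{thm}\label{full}
For every $k$ there is an orthogonal design over $G$ in $k$ variables
with no zero entry.
\end{thm}
\begin{proof}
Let $D$ be a design from Theorem \ref{sparse}, of norm $\nu$. By Lemma
\ref{tile} and Theorem \ref{exist}, we can choose $h$ so that there
are replicas $D_1,\dots,D_h$ of $D$ whose supports have sum $J$, and
also a generalized Hadamard matrix of order $h$. Let $f_1,\dots,f_h$
be its columns. Then $\sum_iD_i\otimes f_if_i^*$ has entries of the
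required form and is orthogonal of norm $h^2\nu$.
\end{proof}

\section{Complementary sequences and the asymptotic existence of
$H(\mu,g)$}\label{Sec:A}

Fix an integer $s\ge2$ such that
\[
\alpha=\frac{\log(2s-1)}{\log s}<1+\varepsilon.
\]
Fix also a design $D$ in $g^{s-1}$ variables from Theorem \ref{full},
and let $c$ be its order. Setting all variables equal to $1$ gives a
generalized Hadamard matrix of order $c$, so there is one of every
order $c^t$. Implied constants below may depend on $G$, $s$ and $c$.

We work over $R[z^{1/2},z^{-1/2}]$, with $(z^e)^*=z^{-e}$. A {\em
$(K,n)$-array} is an orthogonal matrix of order $K$ and norm $Kn$ in
which every entry has the form $\sum_e\gamma_ez^e$, where
$\gamma_e\in G$ and $e$ runs over
\begin{equation}\label{int}
-\tfrac{n-1}2,\ -\tfrac{n-1}2+1,\ \dots,\ \tfrac{n-1}2.
\end{equation}
These are the analogues over $G$ of complete complementary codes
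\cite{SH}. If we multiply such an array by $z^{(n-1)/2}$ and replace
$z$ by a cyclic permutation matrix of order $n$, we obtain a
generalized Hadamard matrix of order $Kn$.

Let $\tau(n)$ be the least $t$ for which a $(c^t,n)$-array exists.
Kronecker products then give such arrays for all $t\ge\tau(n)$. We
have $\tau(1)=0$, and we put $\tau(0)=0$, regarding a zero matrix as
an array with $n=0$. Part (a) of the next lemma is the usual product
construction for complementary codes.

\begin{lem}\label{ops}
Suppose that $(K,n_i)$-arrays exist, where $K=c^t$. Then
\begin{enumerate}
\item[\rm(a)] $\tau(K^jn_0n_1\cdots n_j)\le t$ for every $j\ge0$;
\item[\rm(b)] $\tau(n_1+\dots+n_s)\le(2s-1)t+1$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) If $A$ is a $(K,n)$-array and $A'$ is a $(K,n')$-array, then
\[
A(z)\diag(1,z^n,\dots,z^{(K-1)n})A'(z^{Kn})
\]
is a $(K,Knn')$-array, up to a power of $z^{1/2}$. Now use induction
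on $j$.

(b) Let $n=\sum n_i$. Let $A_i$ be the matrix indexed by $\ZZ_K^s$
which acts as the $(K,n_i)$-array on the $i$th tensor factor and as
the identity on the others. Multiply the $A_i$ by powers of $z^{1/2}$
so that their sets of exponents partition the set (\ref{int}). The
$g^{s-1}$ matrices
\[
X=A_1+\gamma_2A_2+\dots+\gamma_sA_s\qquad(\gamma_i\in G)
\]
and their conjugate transposes commute in pairs, and
$\sum XX^*=g^{s-1}KnI$. Substituting them into $D$ gives an orthogonal
matrix of norm $cKn$. Each of its blocks $Y$ has the form
$\sum_i\gamma_iA_i$ or $\sum_i\gamma_iA_i^*$.

Index the columns $f_a$ of a generalized Hadamard matrix of order
$K^{s-1}$ by the vectors $a\in\ZZ_K^s$ with coordinate sum zero, and
let $T_a$ be the matrix of translation by $a$. Then
$\Omega=\sum_aT_a\otimes f_af_a^*$ is orthogonal of norm $K^{2s-2}$.
Replace every block $Y$ by $\Omega(Y\otimes I)$. The result is
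orthogonal, of order $cK^{2s-1}$ and norm $cK^{2s-1}n$.

For $x,y\in\ZZ_K^s$ and each $i$, there is exactly one $a$ such that
$x+a$ and $y$ agree outside coordinate $i$. So every entry of the
result is a sum of $G$-multiples of one entry from each of the $s$
shifted arrays, or of the conjugates of such entries. The set
(\ref{int}) is symmetric about zero. In both cases, therefore, each of
its exponents occurs once, with a coefficient in $G$.
\end{proof}

An integer is {\em $y$-smooth} if it has no prime factor larger than
$y$. Drappeau and Shao \cite{DS} proved that there is a constant $A$
such that every large integer $m$ is a sum of a bounded number of
squares of $(\log m)^A$-smooth integers. We need only the following
consequence: if $x$ is large, then every positive integer $m\le x$ is
a sum of $O(1)$ positive $(\log x)^A$-smooth integers.

\begin{proof}[Proof of Theorem \ref{main}]
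Iterating Lemma \ref{ops}(b) gives, for any number $k$ of summands,
\begin{equation}\label{sum}
1+\tau(n_1+\dots+n_k)\ll k^\alpha\big(1+\max_i\tau(n_i)\big).
\end{equation}
Put $T(x)=1+\max_{n\le x}\tau(n)$. A $(c,1)$-array exists, so
$\tau(c^j)\le1$ by Lemma \ref{ops}(a). Expansion in base $c$ and
(\ref{sum}) give
\begin{equation}\label{crude}
T(x)\ll(\log x)^\alpha.
\end{equation}

Let $x$ be large, and put
\[
y=(\log x)^A,\qquad K=c^{T(y)},\qquad
\beta=1+\frac{2\log K}{\log y}\ll T(y).
\]
Given $1\le n\le x$, let $j\ge0$ be least with $(K\sqrt y)^j\ge n$,
and write
\[
n=K^jm+n',\qquad 0\le n'<K^j.
\]
Then $m\le y^{j/2}$, and $m$ is a sum of $O(1)$ positive $y$-smooth
integers $m_i$. Merge the prime factors of $m_i$ into factors at most
$y$ for as long as possible. At most one of the resulting factors is
at most $\sqrt y$, so there are at most $j+1$ of them. After padding
with factors $1$, Lemma \ref{ops}(a) gives $\tau(K^jm_i)\le T(y)$.

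By the minimality of $j$, either $n'=0$ or
\[
\log n'\le(1-1/\beta)\log n+\log K.
\]
Repeat the step with $n'$ in place of $n$. After at most
$\lceil\beta\log\log x\rceil$ steps the remainder is at most
$\exp(1+\beta\log K)$. By (\ref{crude}), its value of $\tau$ is
$O(T(y)^{2\alpha})$. We have used $O(T(y)\log\log x)$ summands, so
(\ref{sum}) gives
\begin{equation}\label{boot}
T(x)\ll\big(T(y)^3\log\log x\big)^\alpha.
\end{equation}

Using (\ref{crude}) for $T(y)$ in (\ref{boot}), we get
$T(x)\le(\log\log x)^{O(1)}$. Applied to $y$, this bound gives
$T(y)=(\log\log x)^{o(1)}$. A second use of (\ref{boot}) now yields
\[
T(x)\le(\log\log x)^{\alpha+o(1)}.
\]
Since $\alpha<1+\varepsilon$, there is an integer $b$ with
$\tau(n)\le b(\log\log n)^{1+\varepsilon}$ for all $n\ge3$. The theorem
follows, with $c^b$ in place of $c$.
\end{proof}

\end{document}
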